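\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Partial Pivoting has Square-Root Growth\\ for Every Sub-Gaussian Entry Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $n\times n$ matrices with independent entries, the growth factor of Gaussian elimination with partial pivoting is analyzed. Trefethen conjectured, and Urschel recently proved, that for normal entries it is rarely much larger than $\sqrt n$. Here this law is shown to be universal. For every nondegenerate sub-Gaussian entry distribution, including $\pm1$, $0/1$ and uniform entries, the growth factor lies between $c\sqrt n/\log n$ and $\sqrt n\,e^{C\sqrt{\log n}}$, except with probability below any prescribed power of $1/n$. A smoothed bound for discrete perturbations of an arbitrary matrix is also given. The analysis treats pivoting as adaptive successive selection from a random dictionary, and uses a bound resembling the method of nearby measures from the theory of sparse superposition codes.
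\end{abstract}

\section{Introduction}\label{sec:intro}

Gaussian elimination with partial pivoting is the standard method for solving a dense linear system. Its stability is governed by the growth factor, which compares the largest number produced by the elimination with the largest entry of the input. The growth factor can be as large as $2^{n-1}$ \cite{wilkinson}, yet large values are almost never seen.

To understand this, Trefethen and Schreiber \cite{TS} ran the algorithm on random matrices. They found a small power of $n$, with much the same behavior for normal, uniform and two-point entries. Trefethen \cite[p.~169]{TB} later conjectured that, for normal entries and any $\epsilon,\alpha>0$, growth above $n^{1/2+\epsilon}$ has probability less than $n^{-\alpha}$ when $n$ is large. Huang and Tikhomirov \cite{HT} obtained a polynomial bound, and Urschel \cite{urschel} proved the conjecture.

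Those proofs rest on special properties of the normal distribution. They leave open whether the law depends on the distribution of the entries. For a matrix of random signs we know of no earlier polynomial bound. The present work establishes the square-root law for all sub-Gaussian distributions, with a bound of the same strength as in the normal case.

\subsection{Partial pivoting}\label{sub:pp}

It is convenient to leave the rows in place and record which have been used. Start with $S^{(0)}=A$ and $J_0=\{1,\ldots,n\}$. At time $t$, for $0\le t\le n-1$, the rows not yet used form the set $J_t$. The next \emph{pivot row} $p_{t+1}$ is an $i\in J_t$ that maximizes $|S^{(t)}_{i,t+1}|$, and its entry in column $t+1$ is the \emph{pivot} $u_{t+1}$. Put $J_{t+1}=J_t\setminus\{p_{t+1}\}$ and, for $i\in J_{t+1}$,
\[
L_{i,t+1}=\frac{S^{(t)}_{i,t+1}}{u_{t+1}},\qquad
S^{(t+1)}_{i,j}=S^{(t)}_{i,j}-L_{i,t+1}\,S^{(t)}_{p_{t+1},j}.
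\]
If $u_{t+1}=0$, the column is already eliminated and we take $L_{i,t+1}=0$. In all cases $|L_{i,t+1}|\le1$. Arithmetic is exact.

The \emph{Schur complement} at time $t$ is the array $(S^{(t)}_{i,j}:i\in J_t,\ j>t)$. Let $M_t$ be the largest magnitude of its entries. The growth factor is
\[
\rho(A)=\max_{0\le t<n}M_t\,/\,M_0 .
\]

With discrete entries there are ties. We assume that they are resolved by an ordering of the rows that depends only on the earlier pivot indices $p_1,\ldots,p_t$. The usual rule, which takes the first maximal row in the current arrangement after row swaps, is of this kind. Some such assumption is necessary, as shown in Section~\ref{sec:disc}.

Throughout, $W$ is an $n\times n$ matrix of independent real entries with
\begin{equation}\label{eq:model}
\E W_{ij}=0,\qquad \E W_{ij}^2=1,\qquad \E\exp(W_{ij}^2/K^2)\le2 .
\end{equation}
The entries need not be identically distributed, symmetric or continuous. The vector of all ones is denoted $\one$.

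\subsection{Intuition behind the analysis}

The entry $S^{(t)}_{i,t+1}$ is the inner product of row $i$ with a vector determined by the rows already chosen. Thus the rows form a random dictionary, from which the algorithm repeatedly selects the term of largest inner product. The difficulty is that each selection biases all the terms that remain.

Joseph and Barron \cite{JB} met this difficulty in analyzing their adaptive successive decoder for sparse superposition codes. They condition on the history of the decoder and dominate the law of the remaining statistics by a multiple of a \emph{nearby} product measure. An event that is very unlikely under independence is then still unlikely in truth, so progress can be followed by a deterministic update rule. Our analysis has a similar structure. In \cite{JB} the domination comes from a ratio of normal densities. For pivoting it comes from a coupling, costs a factor $n$, and holds for every distribution.

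The update rule here governs the small singular values of the block of pivot rows. Solving it shows that the Schur complement at time $t$ is a matrix of rank $O(\log n)$ plus a matrix with entries $O(\sqrt{t+\log n})$.

It remains to control the part of low rank. If that part were large for long, it would produce many large pivots, and a determinant inequality forbids this. The argument needs the pivot to be comparable to the largest entry at most steps. For discrete entries a new column could be exactly orthogonal to the large part. We show that this is rare, using the bound $|L_{i,t}|\le1$ itself as a source of anti-concentration.

\subsection{Performance of the algorithm}

\begin{prop}\label{main}
Fix $K\ge1$ and $\alpha>0$. There are positive $c,C,n_0$, depending only on $K$ and $\alpha$, with the following property. Let $n\ge n_0$ and $A=\mu\one\one^T+W$, where $|\mu|\le K$ and $W$ satisfies \eqref{eq:model}. Then, except in an event of probability at most $n^{-\alpha}$,
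\begin{enumerate}[I)]
\item at every time $0\le t<n$,
\[
M_t\le\sqrt{t+1}\;e^{C\sqrt{\log n}};
\]
\item the growth factor satisfies
\[
\frac{c\sqrt n}{\log n}\;\le\;\rho(A)\;\le\;\sqrt n\,e^{C\sqrt{\log n}} .
\]
\end{enumerate}
\end{prop}

The lower bound is attained by an entry of a pivot row. So Part II also holds if growth is defined through the triangular factor $U$ alone. Since $\rho$ is unchanged by scaling, we obtain Trefethen's statement for general distributions.

\begin{cor}\label{cor:univ}
Let the entries of $A$ be independent copies of a fixed nonconstant sub-Gaussian random variable. For all $\epsilon,\alpha>0$ and all large $n$,
\[
\PP\big[\,n^{1/2-\epsilon}\le\rho(A)\le n^{1/2+\epsilon}\,\big]\ge1-n^{-\alpha}.
\]
\end{cor}

The same tools handle a small perturbation of an arbitrary matrix, for instance by random signs.

\begin{prop}\label{smooth}
Fix $K\ge1$ and $\alpha>0$. There are $C,n_0$ such that for all $n\ge n_0$, all deterministic $\bar A$ of operator norm at most $1$, all $0<\sigma\le1$ and all $W$ satisfying \eqref{eq:model},
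\[
\PP\big[\,\rho(\bar A+\sigma W)\le(n/\sigma)^{C\log\log n}\,\big]\ge 1-n^{-\alpha}.
\]
\end{prop}

The proofs are completed in Sections~\ref{sec:rel} and~\ref{sec:smooth}.

\subsection{Comparison with the normal case}

For standard normal entries, Urschel \cite{urschel} proves $\rho\le\sqrt n\,e^{C_\alpha\sqrt{\log n}}$ with probability at least $1-n^{-\alpha}$, with growth measured in $U$. This is the closest earlier result, and Proposition~\ref{main} contains it. His proof uses rotation invariance, together with the log-concavity of a normal vector conditioned on a convex set. Neither is available for random signs. Trefethen \cite{tref} treats the last pivot in the normal case. Spielman and Yu \cite{SY} show that normal matrices have growth $n^{1/2+\epsilon}$ with probability at least $\exp(-O(\epsilon^2\log^3n))$. Hence the exception probability in Corollary~\ref{cor:univ} cannot in general be exponentially small.

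For normal perturbations, Sankar, Spielman and Teng \cite{SST} analyzed elimination without pivoting. With partial pivoting, Sankar \cite{sankar} obtained $(n/\sigma)^{O(\log n)}$, and Urschel \cite{urschel} improved this to $n^{O(1)}\sigma^{-O(\log\log n)}$. Proposition~\ref{smooth} has the same form as the latter bound when $\sigma$ is polynomially small, and is weaker for larger $\sigma$. What is new is that the noise may be discrete. For the condition number, the corresponding extension is due to Tao and Vu \cite{TV}.

\subsection{Related work in random matrix theory}

Several ingredients have earlier sources. Huang and Tikhomirov \cite{HT} view the unused rows as normal vectors conditioned on a random polytope, which is a relative of Lemma~\ref{lem:nearby}. Controlling all but a few singular values first, and treating the rest separately, is the strategy of both \cite{HT} and \cite{urschel}. A union bound over the pivot rows of a short stretch of steps, which we use for Proposition~\ref{smooth}, appears in \cite{sankar,HT,urschel}. The estimate it is applied to is of the kind studied by Nguyen \cite{nguyen}.

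Following a resolvent along characteristic curves is an established way to prove local laws; see von Soosten and Warzel \cite{SW}. Our time variable is the step of the elimination. The splitting of a null vector into sparse and spread parts is as in Rudelson and Vershynin \cite{RV08}. The determinant inequality is a variant of Wilkinson's argument for complete pivoting \cite{wilkinson}, altered to tolerate small pivots and a large part of low rank.

Section~\ref{sec:alg} gives deterministic properties of the algorithm. Section~\ref{sec:analysis} contains the distributional analysis. Section~\ref{sec:rel} proves Proposition~\ref{main} and Section~\ref{sec:smooth} proves Proposition~\ref{smooth}. Section~\ref{sec:disc} discusses the assumptions. Three longer proofs are in the appendices.

\section{The Algorithm}\label{sec:alg}

In this section $A$ is any real matrix. We write $\|\cdot\|$ for the Euclidean and operator norms.

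\subsection{The elimination vectors}

Let $P_t=\{p_1,\ldots,p_t\}$. For $i\in J_t$ define $y_{t,i}\in\Rbb^n$ by
\begin{equation}\label{eq:y}
y_{0,i}=e_i,\qquad y_{t+1,i}=y_{t,i}-L_{i,t+1}\,y_{t,p_{t+1}} .
\end{equation}
Then $S^{(t)}_{i,j}=\ip{y_{t,i}}{Ae_j}$, and this vanishes for $j\le t$. The vector $y_{t,i}$ is supported on $P_t\cup\{i\}$, has $i$th coordinate $1$, and depends only on the first $t$ columns of $A$. Put $m_t=\max_{i\in J_t}\|y_{t,i}\|$. From \eqref{eq:y},
\begin{equation}\label{eq:double}
m_0=1,\qquad 1\le m_{t+1}\le2m_t .
\end{equation}
An elimination vector has coordinates at every scale between $1$ and its length, in the following sense.

\begin{lem}\label{lem:scales}
Each $y=y_{t,i}$ satisfies
\begin{equation}\label{eq:scales}
\sum_{j:\,|y_j|\le\lambda}|y_j|\;\ge\;\lambda\qquad\text{for all }1\le\lambda\le\|y\| .
\end{equation}
\end{lem}

\begin{proof}
Restrict to the coordinates $p_1,\ldots,p_t,i$, in this order. Let $L$ be the unit lower triangular matrix of the multipliers of these rows. Let $Y$ have rows $y_{0,p_1},\ldots,y_{t-1,p_t},y_{t,i}$. By \eqref{eq:y} we have $LY=I$, hence $YL=I$. The last row $z$ of $Y$ therefore has $z_{t+1}=1$ and $|z_s|\le\sum_{j>s}|z_j|$ for $s\le t$.

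If no coordinate exceeds $\lambda$ in magnitude, the sum in \eqref{eq:scales} is at least $\|y\|$. Otherwise take the last $s$ with $|z_s|>\lambda$. Then $s\le t$, and the later coordinates have magnitudes at most $\lambda$ with sum at least $|z_s|$.
\end{proof}

\subsection{Large pivots are few}

\noindent\textbf{Definition:} Time $t$ is \emph{$(\Lambda,N)$-regular} if the Schur complement at time $t$ is the sum of a matrix with entries bounded by $\Lambda$ and a matrix of rank at most $N$. For $D>1$, time $t$ is \emph{$D$-bad} if $m_t\ge D$ and $|u_{t+1}|\le m_t/D$.

\begin{lem}\label{lem:descent}
Let $0\le t\le k<n$ and $T\ge\max\{1,k-t\}$. Let $\Lambda,\Gamma,E\ge1$. Suppose at most $B$ of the times in $[t,k)$ are $D$-bad.
\begin{enumerate}[(a)]
\item If time $t$ is $(\Lambda,N)$-regular and $M_t\le\Gamma$, then the number of $s\in[t,k)$ with $m_s>D^2\Lambda$ is at most
\[
B+\frac{T\log(2T)+N\log\Gamma}{\log D}.
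\]
\item If $m_t\le\Lambda$ and $M_t\le Em_t$, there is $t'\in[t,k]$ with
\[
m_{t'}\le ED^2\Lambda\qquad\text{and}\qquad k-t'\le B+1+\frac{T\log(2T)}{\log D}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $r=k-t\ge1$. Let $S$ be the submatrix of $S^{(t)}$ with rows $p_{t+1},\ldots,p_k$ and columns $t+1,\ldots,k$. The elimination gives $S=LU$. Here $L$ is unit lower triangular with entries bounded by $1$, and $U$ is upper triangular with diagonal $u_{t+1},\ldots,u_k$. Let $\Sigma$ be the diagonal matrix of the signs of these pivots, with sign $+1$ for a zero pivot, and consider
\[
S'=S+\Lambda L\Sigma=L(U+\Lambda\Sigma).
\]
The entries of $S'$ are at most $2\Lambda\Gamma$ in magnitude, so its singular values are at most $2r\Lambda\Gamma$. Up to a matrix of rank at most $N$, its entries are bounded by $2\Lambda$. So at most $N$ singular values exceed $2r\Lambda$. Consequently,
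\[
\prod_{s=t}^{k-1}\Big(1+\frac{|u_{s+1}|}{\Lambda}\Big)=\frac{|\det S'|}{\Lambda^r}\le(2r)^r\,\Gamma^N .
\]
If $s$ is not bad and $m_s>D^2\Lambda$, then $|u_{s+1}|>D\Lambda$, and its factor exceeds $D$. This proves (a).

In (b), time $t$ is $(E\Lambda,0)$-regular. Let $t'$ be the last time in $[t,k]$ with $m_{t'}\le ED^2\Lambda$. It exists because $t$ qualifies. Every time strictly between $t'$ and $k$ is counted in (a), applied with $E\Lambda$ and $N=0$.
\end{proof}

\section{Analysis}\label{sec:analysis}

Write $\ell=\log n$. The letters $c,C$ denote positive constants that depend only on $K$ and $\alpha$ and may change from line to line. We take $n$ large in terms of $K$ and $\alpha$. A statement holds \emph{with high probability} if it fails with probability at most $n^{-\alpha-1}$. Only a bounded number of such statements are used.

Let $\Fcal_t$ be the $\sigma$-field of the first $t$ columns of $W$, and let $w_i$ be row $i$ of $W$. For a real random variable $Z$, put $\Lcal(Z,r)=\sup_z\PP[|Z-z|\le r]$.

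We use the following standard facts. In them, $x$ has independent coordinates satisfying \eqref{eq:model}, the objects $Q,\Pi,v,z$ are deterministic, and $s\ge1$.
\begin{enumerate}[(F1)]
\item Except with probability $2e^{-s}$, one has $|x^TQx-\tr Q|\le C(\sqrt s\,\|Q\|_F+s\|Q\|)$. This is the Hanson--Wright inequality \cite{RV13}.
\item If $\Pi$ has $q$ orthonormal rows, then $\PP[\|\Pi x-z\|<\sqrt q/2]\le2e^{-cq}$ \cite{RV13}.
\item Except with probability $2e^{-s}$, one has $|\ip vx|\le C\sqrt s\,\|v\|$. Except with the same probability, a fixed $a\times b$ submatrix of $W$ has norm at most $C(\sqrt a+\sqrt b+\sqrt s)$ \cite{vershynin}.
\item If the $Z_j$ are independent, $\sum\Var Z_j=V>0$, and $\E|Z_j-\E Z_j|^3\le a\Var Z_j$, then $\Lcal(\sum Z_j,r)\le C(r+a)/\sqrt V$. This follows from the Berry--Esseen theorem \cite{feller}.
\item For $v\ne0$, one has $\Lcal(\ip vx,\|v\|/2)\le1-c$. This is the Paley--Zygmund inequality applied to $(\ip vx-z)^2$.
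\end{enumerate}
In the rest of this section $A=\mu\one\one^T+W$, as in Proposition~\ref{main}.

\subsection{The nearby distribution}

The \emph{history} $\Hcal_t$ consists of the indices $p_1,\ldots,p_t$ and the complete rows $w_{p_1},\ldots,w_{p_t}$. An unused row is not independent of the history, since it has lost $t$ comparisons. Nevertheless their joint law is dominated by a product measure.

\begin{lem}\label{lem:nearby}
Let $t<n$. For each $i$ there is a probability measure $\QQ_i$ on pairs (history, row), under which the row is independent of the history and has the law of $w_i$, such that for every measurable set $\mathcal E$,
\[
\PP\big[\,i\in J_t,\ (\Hcal_t,w_i)\in\mathcal E\,\big]\le\QQ_i[\mathcal E].
\]
In particular, if $\PP[(\mathsf h,w_i)\in\mathcal E]\le\delta$ for every fixed history $\mathsf h$ and every $i$, then
\[
\PP\big[\,(\Hcal_t,w_i)\in\mathcal E\text{ for some }i\in J_t\,\big]\le n\delta .
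\]
\end{lem}

\begin{proof}
Run the algorithm for $t$ steps with row $i$ barred from selection, keeping the same rule for ties. The resulting history $\Hcal_t^{(i)}$ is a function of the other rows, so it is independent of $w_i$. Let $\QQ_i$ be the law of $(\Hcal_t^{(i)},w_i)$.

Suppose the two runs have the same first $s$ pivot rows. Then they have the same reduced rows other than $i$, and the same ordering for ties. If $p_{s+1}\ne i$, that row also wins in the barred run. By induction, $\Hcal_t=\Hcal_t^{(i)}$ on the event $i\in J_t$. This gives the first claim, and summing over $i$ gives the second.
\end{proof}

The conclusion covers all unused rows at once, so it covers the next pivot row.

\subsection{Analysis of a single step}

Let $X_t$ be the $t\times t$ submatrix of the centered matrix $W$ with rows $p_1,\ldots,p_t$ and columns $1,\ldots,t$. We follow its singular values through the function
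\[
h_t(\eta)=\eta+\eta\,\tr\,(X_t^TX_t+\eta^2I)^{-1},\qquad\eta>0,
\]
with $h_0(\eta)=\eta$. If the singular values are $s_j$, then
\begin{equation}\label{eq:count}
\eta\,h_t(\eta)=\eta^2+\sum_{j=1}^t\frac{\eta^2}{s_j^2+\eta^2}.
\end{equation}
This is increasing in $\eta$, and is at least half the number of $s_j\le\eta$. Termwise differentiation shows that any function $f(\eta)=\eta+\sum_j\omega_j\,\eta/(s_j^2+\eta^2)$ with $\omega_j\ge0$ satisfies
\begin{equation}\label{eq:deriv}
|f'|\le f/\eta,\qquad|f''|\le6f/\eta^2 .
\end{equation}
For $i\in J_t$, let $x_{t,i}$ consist of the first $t$ coordinates of $w_i$, and put
\[
\chi_{t,i}(\eta)=\eta+\eta\,x_{t,i}^T(X_t^TX_t+\eta^2I)^{-1}x_{t,i}.
\]

\begin{lem}\label{lem:step}
Always $|h_{t+1}(\eta)-h_t(\eta)|\le1/\eta$. With high probability, for all $t<n$ and all $\eta\in[1/n,n]$ for which $N=\eta h_t(\eta)$ is at least $\ell$,
\begin{align}
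\Big|\,h_{t+1}(\eta)-h_t(\eta)-\frac{h_t'(\eta)}{h_t(\eta)}\,\Big|&\le C\,h_t(\eta)\,\frac{\sqrt\ell}{N^{3/2}},\label{eq:update}\\
\big|\,\eta\,\chi_{t,i}(\eta)-N\,\big|&\le C\sqrt{\ell N}\qquad\text{for all }i\in J_t.\label{eq:chi}
\end{align}
\end{lem}

The proof, which rests on Lemma~\ref{lem:nearby}, is in Appendix~\ref{app:step}.

\subsection{Accumulating the steps}

The update \eqref{eq:update} is a discrete form of the equation $\partial_th=\partial_\eta h/h$. Its solutions are constant on curves with $d\eta/dt=-1/h$. Traced backward in time, such a curve moves to larger $\eta$, where the errors are smaller, and the errors turn out to be summable.

Set $N_*=C_*\ell$, where $C_*$ is a sufficiently large constant. Let $\eta_k$ be the smallest $\eta\ge1/n$ with $\eta h_k(\eta)\ge N_*$. It is a function of $X_k$.

\begin{lem}\label{lem:local}
On the event of Lemma~\ref{lem:step}, for every $k<n$,
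\[
\eta_k\,h_k(\eta_k)=N_*\qquad\text{and}\qquad\frac{k+N_*}8\le h_k(\eta_k)^2\le6\,(k+N_*).
\]
\end{lem}

\begin{proof}
Put $a_k=\eta_k$. For $t=k-1,\ldots,0$, use the intermediate value theorem to choose $a_t>a_{t+1}$ with
\[
a_t-1/h_t(a_t)=a_{t+1}.
\]
Write $H_t=h_t(a_t)$ and $N_t=a_tH_t$, so that $a_{t+1}=a_t(1-1/N_t)$. By \eqref{eq:count} we have $a_k^2\le N_*$ and $N_*\le N_k\le N_*+k$. We show by downward induction on $t$ that
\begin{equation}\label{eq:ind}
H_{t+1}=H_t\big(1+O(\sqrt\ell\,N_t^{-3/2})\big),\qquad\tfrac12\le N_t-N_{t+1}\le\tfrac32 ,
\end{equation}
where the implied constant does not depend on $C_*$.

By the earlier cases, $N_*\le N_{t+1}\le3n$. Since $a_{t+1}^2\le N_{t+1}$, the point $a_{t+1}$ lies in $[1/n,n]$. Monotonicity in \eqref{eq:count} and the first claim of Lemma~\ref{lem:step} give
\[
N_t\ge a_{t+1}h_t(a_{t+1})\ge N_{t+1}-1\ge\ell .
\]
In particular $a_t\le2a_{t+1}$. By \eqref{eq:deriv}, on the interval $[a_{t+1},a_t]$ the function $h_t$ stays within a factor $2$ of $H_t$, while $|h_t''|\le CH_t/a_t^2$ and $|(h_t'/h_t)'|\le C/a_t^2$. The interval has length $1/H_t$. Taylor expansion at $a_t$ therefore gives
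\[
h_t(a_{t+1})=H_t-\frac{h_t'(a_t)}{H_t}+O\Big(\frac{H_t}{N_t^2}\Big),\qquad
\frac{h_t'(a_{t+1})}{h_t(a_{t+1})}=\frac{h_t'(a_t)}{H_t}+O\Big(\frac{H_t}{N_t^2}\Big).
\]
Add these and apply \eqref{eq:update} at $\eta=a_{t+1}$, where $\eta h_t(\eta)\ge N_t/4$. The derivative terms cancel, leaving the first part of \eqref{eq:ind}. Then
\[
N_{t+1}=(N_t-1)\,H_{t+1}/H_t=N_t-1+O\big(\sqrt{\ell/N_t}\big),
\]
which gives the second part when $C_*$ is large.

It follows that $N_t\ge N_*+(k-t)/2$. Hence $\sum_{t<k}\sqrt\ell\,N_t^{-3/2}\le4/\sqrt{C_*}$, and so $H_0/2\le H_k\le2H_0$ when $C_*$ is large. Since $h_0(\eta)=\eta$,
\[
H_0^2=N_0\in[\,N_k+k/2,\ N_k+3k/2\,].
\]
In particular $H_k\le2\sqrt{3n}$. As $a_kH_k\ge N_*$, this rules out $a_k=1/n$. By continuity $N_k=N_*$, and the stated bounds follow.
\end{proof}

\subsection{Separation of the Schur complement}

\begin{lem}\label{lem:sep}
With high probability, the following hold for every $k<n$.
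\begin{enumerate}[(a)]
\item Time $k$ is $(C\sqrt{k+\ell},\,C\ell)$-regular.
\item $M_k\le C\sqrt\ell\,m_k$.
\item $\|y_{k,i}\|^2\ge c\,k/\ell$ for all $i\in J_k$.
\end{enumerate}
\end{lem}

\begin{proof}
For $k=0$ the claims follow from (F3), so let $k\ge1$. Abbreviate $X=X_k$, $\eta=\eta_k$, $x=x_{k,i}$, $\chi=\chi_{k,i}(\eta)$ and $y=y_{k,i}$. Write $y=e_i+z$, and identify vectors supported on $P_k$, such as $z$, with vectors in $\Rbb^k$. Since $y$ is orthogonal to the first $k$ columns of $A$,
\begin{equation}\label{eq:null}
X^Tz=-x-\mu\ip y\one\,\one .
\end{equation}
By \eqref{eq:chi} and Lemma~\ref{lem:local}, for large $C_*$,
\begin{equation}\label{eq:sizes}
\frac{N_*}2\le\eta\chi\le2N_*,\qquad
\frac{k+N_*}{8N_*}\le\frac{N_*}{\eta^2}\le\frac{6(k+N_*)}{N_*}.
\end{equation}

(a) Let $X=\sum_js_jf_jg_j^T$ be a singular value decomposition, and put $X^\natural=\sum_{s_j>\eta}s_j^{-1}f_jg_j^T$. Then $X^\natural X^T$ is the projection on the $f_j$ with $s_j>\eta$. Applying $X^\natural$ to \eqref{eq:null} shows that $y$ differs from
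\[
\tilde y_i=e_i-X^\natural x
\]
by a vector in the span of $X^\natural\one$ and the $f_j$ with $s_j\le\eta$. This span does not depend on $i$. By \eqref{eq:count}, its dimension is at most $2N_*+1$. The mean of $A$ contributes one further rank. So the Schur complement differs from the array $\ip{\tilde y_i}{We_j}$, $j>k$, by a matrix of rank at most $2N_*+2$.

Now $\|\tilde y_i\|^2\le2\chi/\eta\le C(k+\ell)/\ell$ by \eqref{eq:sizes}. Also $\tilde y_i$ is $\Fcal_k$-measurable. By (F3) and a union bound over $k,i,j$, the entries of the array are at most $C\sqrt\ell\,\|\tilde y_i\|\le C\sqrt{k+\ell}$ in magnitude.

(b) Let $W_{[k]}$ consist of the first $k$ columns of $W$. By (F3) and a union bound over supports, with high probability, for all $k\ge1$,
\begin{equation}\label{eq:sparseup}
\|W_{[k]}^Tv\|\le C\sqrt{k\ell}\,\|v\|\quad\text{whenever $v$ has at most $k+1$ nonzero coordinates.}
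\end{equation}
Since $W_{[k]}^Ty=-\mu\ip y\one\one$, this gives $|\mu\ip y\one|\le C\sqrt\ell\,\|y\|$. As in (a), $|\ip y{We_j}|\le C\sqrt\ell\,\|y\|$ for all $j>k$. Adding the two bounds proves (b).

(c) Put $G=(X^TX+\eta^2I)^{-1/2}$ and $v=G\one/\|G\one\|$. Apply $G$ to \eqref{eq:null} and project orthogonally to $v$. Since $\|GX^T\|\le1$,
\[
\|z\|^2\ge\|Gx\|^2-\ip{Gv}x^2 .
\]
The vector $Gv$ is a function of the history and has norm at most $1/\eta$. By Lemma~\ref{lem:nearby} and (F3), with high probability $\ip{Gv}x^2\le C\ell/\eta^2$ for all $k$ and $i$, with $C$ independent of $C_*$. Thus for large $C_*$,
\[
\|y\|^2=1+\|z\|^2\ge\frac{\eta\chi-C\ell}{\eta^2}\ge\frac{N_*}{4\eta^2},
\]
and \eqref{eq:sizes} completes the proof.
\end{proof}

\subsection{Small pivots are few}

To bound a pivot from below, we need anti-concentration for the inner product of an elimination vector with a new column. Property \eqref{eq:scales} supplies it, whatever the matrix from which the vector came.

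\begin{lem}\label{lem:smallball}
Let $y\ne0$ have at most $d$ nonzero coordinates and satisfy \eqref{eq:scales}. Let $x$ have independent coordinates satisfying \eqref{eq:model}. Then for every $\lambda\ge1$,
\[
\Lcal(\ip yx,\lambda)\le\big(C\,d^2\lambda/\|y\|\big)^{c}.
\]
\end{lem}

The proof is in Appendix~\ref{app:smallball}. The factor $d^2$ is harmless in the early steps. In the later steps we use instead that null vectors are spread out.

\begin{lem}\label{lem:bad}
Let $D=e^{3\sqrt\ell}$. With high probability, every interval of at most $2\ell^2$ consecutive times contains at most $C\sqrt\ell$ times that are $D$-bad.
\end{lem}

\begin{proof}
Fix $t$. Let $y$ be the first of the $y_{t,i}$ with norm $m_t$, and let $x=We_{t+1}$. The vector $y$ is $\Fcal_t$-measurable, and $|u_{t+1}|\ge|\ip y{Ae_{t+1}}|$. So the conditional probability that $t$ is bad is zero if $m_t<D$, and otherwise is at most $\Lcal(\ip yx,\|y\|/D)$. If $t\le e^{\sqrt\ell}$, this is at most $e^{-c\sqrt\ell}$ by Lemmas~\ref{lem:scales} and~\ref{lem:smallball} with $d=t+1$.

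Now let $t>e^{\sqrt\ell}$, and put $V=W_{[t]}(I-\one\one^T/t)$. Then $V^Ty=0$. Let $\mathcal G_t\in\Fcal_t$ be the event that \eqref{eq:sparseup} holds for $k=t$ and that all entries of $VV^T-(t-1)I$ are at most $C\sqrt{t\ell}$ in magnitude. By (F1), applied to single rows and to concatenated pairs of rows, all the $\mathcal G_t$ hold with high probability.

Write $y=y'+y''$, where $y'$ keeps the $q=\lfloor t^{1/3}\rfloor$ coordinates of largest magnitude. On $\mathcal G_t$,
\[
\tfrac t4\|y'\|^2\le\big(t-1-Cq\sqrt{t\ell}\big)\|y'\|^2\le\|V^Ty'\|^2=\|V^Ty''\|^2\le Ct\ell\,\|y''\|^2 .
\]
Thus $\|y''\|\ge c\|y\|/\sqrt\ell$, while every coordinate of $y''$ is at most $\|y\|/\sqrt q$ in magnitude. Condition on the coordinates of $x$ in the support of $y'$ and use (F4). This gives
\[
\Lcal(\ip yx,\|y\|/D)\le C\sqrt\ell\,\big(D^{-1}+q^{-1/2}\big)\le e^{-c\sqrt\ell}.
\]

For $t\le e^{\sqrt\ell}$ let $\mathcal G_t$ be the whole space. The event that $t$ is bad and $\mathcal G_t$ holds belongs to $\Fcal_{t+1}$, and has probability at most $e^{-c\sqrt\ell}$ given $\Fcal_t$. So the chance that it occurs at $B$ times in some interval of the stated length is at most $n(2\ell^2)^Be^{-cB\sqrt\ell}$. This is less than $n^{-\alpha-2}$ for $B=\lceil C\sqrt\ell\rceil$ with $C$ large.
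\end{proof}

\section{Reliability of the Algorithm}\label{sec:rel}

\begin{proof}[\textbf{Proof of Proposition~\ref{main}}]
Work on the events of Lemmas~\ref{lem:sep} and~\ref{lem:bad}. Let $D=e^{3\sqrt\ell}$. Let $B=C\sqrt\ell$ be the bound on the number of bad times, and let $E=C\sqrt\ell$ be the factor in Lemma~\ref{lem:sep}(b). We prove by induction on $k$ that
\begin{equation}\label{eq:goal}
m_k\le\sqrt{k+1}\;e^{C\sqrt\ell}.
\end{equation}
Of the induction hypothesis we use only the consequence $m_t\le n$ for $t<k$, so the constant does not accumulate.

Put $T_0=\lceil\ell^2\rceil$ and $\Lambda=C\sqrt{k+\ell}$. First we find $t_0\in[k-T_0,k]$ with $m_{t_0}\le D^2\Lambda$. If $k\le T_0$, take $t_0=0$. Otherwise the time $t=k-T_0$ is $(\Lambda,C\ell)$-regular and has $M_t\le n^2$. By Lemma~\ref{lem:descent}(a), the number of times $s\in[t,k)$ with $m_s>D^2\Lambda$ is at most
\[
B+\frac{T_0\log(2T_0)+C\ell^2}{3\sqrt\ell}<T_0 .
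\]
So $t_0$ exists.

Next apply Lemma~\ref{lem:descent}(b) four times. For $T\le T_0$ we have $\log(2T)/\log D\le\ell^{-2/5}$. We obtain times $t_j\in[k-T_j,k]$, for $j=1,\ldots,4$, with
\[
m_{t_j}\le(ED^2)^j\,D^2\Lambda,\qquad T_j=B+1+\ell^{-2/5}\,T_{j-1}.
\]
Here $T_4\le2(B+1)+\ell^{-8/5}T_0\le C\sqrt\ell$. The remaining steps are covered by \eqref{eq:double}:
\[
m_k\le2^{T_4}(ED^2)^4D^2\Lambda\le\sqrt{k+1}\;e^{C\sqrt\ell}.
\]
This proves \eqref{eq:goal}, and Lemma~\ref{lem:sep}(b) gives Part I. By (F5) and (F3), with high probability $1/2\le M_0\le C\sqrt\ell$. The upper bound of Part II follows.

For the lower bound take $k=\lfloor n/2\rfloor$ and $y=y_{k,p_{k+1}}$. By Lemma~\ref{lem:sep}(c), $\|y\|\ge c\sqrt{n/\ell}$. The vector $y$ is $\Fcal_{k+1}$-measurable. Given $\Fcal_{k+1}$, the entries $\ip y{Ae_j}$ of this pivot row, for $j\ge k+2$, are independent. By (F5), each exceeds $\|y\|/2$ in magnitude with probability at least $c$. At least one does so, except with probability $e^{-cn}$. Dividing by $M_0$ gives $\rho(A)\ge c\sqrt n/\ell$.
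\end{proof}

\section{Perturbations of an Arbitrary Matrix}\label{sec:smooth}

After scaling, take $A=\bar A/\sigma+W$, and put $R=n/\sigma$. Lemma~\ref{lem:sep} does not apply to a general mean. Its place is taken by the following statement, in which the rank is proportional to the square root of the number of steps taken.

\begin{lem}\label{lem:block}
With high probability, $\|A\|\le R$, and for all $0\le t<t'<n$ the time $t'$ is
\[
\big(R^3m_t,\ C\sqrt{(t'-t)\,\ell}\,\big)\text{-regular.}
\]
\end{lem}

The proof is in Appendix~\ref{app:block}.

\begin{proof}[\textbf{Proof of Proposition~\ref{smooth}}]
Let $D=R^{C_1}$, with $C_1\ge4$ a large constant. Argue as at the start of the proof of Lemma~\ref{lem:bad}, using Lemmas~\ref{lem:scales} and~\ref{lem:smallball} with $d=n$. Each time is $D$-bad with probability at most $(Cn^2/D)^c\le n^{-\alpha-2}$. So with high probability no time is bad. Assume this and the event of Lemma~\ref{lem:block}. Then $M_t\le Rm_t$ for all $t$.

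We show by induction on $k$ that $m_k\le R^{C\log\ell}$. Of the hypothesis we use only $m_t\le R^{\ell}$ for $t<k$. Define $T_0=n$ and $T_{j+1}=\lceil\ell^2\sqrt{T_j}\,\rceil$, and let $\Lambda_j=(D^2R^3)^j$. We claim that for each $j$ there is $t_j\in[k-T_j,k]$ with $m_{t_j}\le\Lambda_j$.

Take $t_0=0$. If $k-t_j\le T_{j+1}$, take $t_{j+1}=t_j$. Otherwise $t=k-T_{j+1}$ is later than $t_j$. So it is $(R^3\Lambda_j,C\sqrt{T_j\ell})$-regular, and it has $M_t\le R^{\ell+1}$. By Lemma~\ref{lem:descent}(a), the number of $s\in[t,k)$ with $m_s>\Lambda_{j+1}$ is at most
\[
\frac{T_{j+1}\log(2n)+C\sqrt{T_j\ell}\,(\ell+1)\log R}{4\log R}
\le\frac{T_{j+1}}2+C\ell^{3/2}\sqrt{T_j}<T_{j+1}.
\]
This proves the claim.

The numbers $\tau_j=T_j/(4\ell^4)$ satisfy $\tau_{j+1}\le\sqrt{\tau_j}$. Hence $T_j\le11\ell^4$ at $j=\lceil\log_2\ell\rceil$. Now apply Lemma~\ref{lem:descent}(b) four times, with $B=0$ and $E=R$. Each application replaces the bound $T$ on the distance from $k$ by at most $1+\ell^{-4/5}T$, so the final distance is at most $\ell$. By \eqref{eq:double},
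\[
m_k\le2^{\ell}(RD^2)^4\Lambda_j\le R^{C\log\ell}.
\]
This completes the induction. Finally, $M_0\ge1/2$ with high probability by (F5), and then $\rho(A)\le2R\max_km_k$.
\end{proof}

\section{Discussion}\label{sec:disc}

The square-root law for partial pivoting holds for all sub-Gaussian entry distributions. The selection rule enters the spectral analysis only through Lemma~\ref{lem:nearby}, which uses just one property: removing a row that was not chosen does not change the choices. That the largest entry is chosen matters in the treatment of the part of rank $O(\log n)$.

Proposition~\ref{main} is false if ties may be broken arbitrarily. Let the entries be uniform on $\{-1,0,1\}$ and let $r=\lfloor0.9\log_3n\rfloor$. With probability tending to one, every pattern occurs in the first $r$ columns. These patterns include the rows of Wilkinson's $r\times r$ matrix, which has $1$ on the diagonal and in the last column, $-1$ below the diagonal, and $0$ elsewhere. Choosing these rows in order leaves each of the first $r-1$ columns unchanged until it is eliminated, so each choice is tied for the maximum. Column $r$ reaches $2^{r-1}$, which exceeds $n^{0.56}$ for large $n$. This way of breaking ties looks ahead at later columns, and the rule of Section~\ref{sub:pp} excludes it.

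We have not treated floating point arithmetic, where rounding can decide ties. Nor have we treated entries with only finitely many moments. For those, the estimate in Lemma~\ref{lem:step} would leave a rank that is a small power of $n$. Lemma~\ref{lem:descent} would then have to be applied an unbounded number of times, and a further idea seems to be needed.

\appendices

\section{Proof of Lemma \ref{lem:step}}\label{app:step}

Fix $t<n$, and write $X=X_t$ and $h=h_t$. Let $b$ be column $t+1$ of $W$ restricted to $P_t$, and let $V=[X:b]$. For $i\in J_t$, let $v_i$ consist of the first $t+1$ coordinates of $w_i$. Define
\begin{align*}
\phi(\eta)&=\eta+\eta\,b^T(XX^T+\eta^2I)^{-1}b,\\
\psi_i(\eta)&=\eta+\eta\,v_i^T(V^TV+\eta^2I)^{-1}v_i,\\
\tilde h(\eta)&=\eta+\eta\,\tr\,(V^TV+\eta^2I)^{-1},
\end{align*}
and put $\psi=\psi_{p_{t+1}}$. Each of these satisfies \eqref{eq:deriv}. The formula for the determinant of a rank one update gives
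\begin{align*}
\det(V^TV+\eta^2I)&=\eta^2\det(VV^T+\eta^2I)=\eta\,\phi\,\det(X^TX+\eta^2I),\\
\det(X_{t+1}^TX_{t+1}+\eta^2I)&=(\psi/\eta)\det(V^TV+\eta^2I).
\end{align*}
Taking half the logarithmic derivative in $\eta$,
\begin{equation}\label{eq:exact}
\tilde h-h=\frac12\Big(\frac1\eta+\frac{\phi'}\phi\Big),\qquad
h_{t+1}-h=\frac12\Big(\frac{\phi'}\phi+\frac{\psi'}\psi\Big).
\end{equation}
With \eqref{eq:deriv}, this gives $|h_{t+1}-h|\le1/\eta$, and also
\begin{equation}\label{eq:tilde}
|\tilde h-h|\le1/\eta,\qquad|\tilde h'-h'|\le4/\eta^2 .
\end{equation}

We claim that with high probability, for all $t<n$, $\eta\in[1/n,n]$ and $i\in J_t$, each of $f=\phi,\psi_i,\chi_{t,i}$ satisfies
\begin{equation}\label{eq:conc}
|f-h|+\eta\,|f'-h'|\le C\,\frac{\sqrt{\ell N}+\ell}{\eta},\qquad N=\eta h(\eta).
\end{equation}

First fix $\eta$. The matrix $Q=\eta(XX^T+\eta^2I)^{-1}$ has $\|Q\|\le1/\eta$ and $\|Q\|_F^2\le\|Q\|\tr Q\le N/\eta^2$. The same bounds hold for $\eta\,dQ/d\eta$, whose eigenvalues are no larger in magnitude. Given $\Fcal_t$, the vector $b$ has independent coordinates satisfying \eqref{eq:model}. So (F1) with $s=C\ell$ gives \eqref{eq:conc} for $\phi$, except with probability $n^{-\alpha-20}$.

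For $\psi_i$ and $\chi_{t,i}$, the matrices of the quadratic forms are functions of $\Hcal_t$, and the vectors are parts of $w_i$. For a fixed history, (F1) applies in the same way. It centers $\chi_{t,i}$ at $h$ and $\psi_i$ at $\tilde h$, and \eqref{eq:tilde} allows $\tilde h$ to be replaced by $h$. Lemma~\ref{lem:nearby} then gives \eqref{eq:conc} for all $i\in J_t$, except with probability $n^{-\alpha-19}$.

Take a union bound over $t$ and over a grid of spacing $n^{-10}$ in $[1/n,n]$. By (F3), except with exponentially small probability, all rows and columns of $W$ have norm at most $n$. Then each function above is at most $2n^3$ on $[1/n,n]$. By \eqref{eq:deriv}, the left side of \eqref{eq:conc} has Lipschitz constant $O(n^4)$. The right side is at least $1/n$ and changes by a bounded factor between neighboring grid points. This proves the claim.

If $N\ge\ell$, then \eqref{eq:conc} for $\chi_{t,i}$ gives \eqref{eq:chi}. For $f=\phi$ or $f=\psi$, it gives
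\[
\Big|\frac{f'}f-\frac{h'}h\Big|\le\frac{|f'-h'|}h+\frac{|f'|}f\,\frac{|f-h|}h
\le\frac{C\sqrt{\ell N}}{\eta^2h}=C\,h\,\frac{\sqrt\ell}{N^{3/2}} .
\]
Substituting in \eqref{eq:exact} yields \eqref{eq:update}. \hfill$\square$

\section{Anti-Concentration from Bounded Multipliers}\label{app:smallball}

We prove Lemma~\ref{lem:smallball}. We may assume $\lambda\le\|y\|$. Choose $K_1\ge1$, depending only on $K$, such that each coordinate has $\PP[|x_i|\le K_1]\ge1/2$ and has variance at least $1/2$ given $|x_i|\le K_1$.

\emph{Choice of blocks.} Put $\lambda_1=\|y\|$. Suppose $\lambda_j\ge\lambda$ has been defined. For $k\ge0$, let $n_k$ count the coordinates with $2^{-k-1}\lambda_j<|y_i|\le2^{-k}\lambda_j$. By \eqref{eq:scales}, $\sum_kn_k2^{-k}\ge1$. Since $\sum_k2^{-k/2}<4$, there is $k=k_j$ with $n_k\ge2^{k/2}/4$. Let $I_j$ consist of exactly $\lceil2^{k_j/2}/4\rceil$ of the coordinates counted by $n_{k_j}$, and set
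\[
a_j=2^{-k_j}\lambda_j,\qquad\lambda_{j+1}=\frac{a_j}{16K_1}.
\]
The blocks $I_j$ are disjoint, and $\sum_{i\in I_j}|y_i|\le\lambda_j$. Since $n_{k_j}\le d$, we have $2^{k_j}\le16d^2$. Let $J\ge0$ be the last index with $\lambda_{J+1}\ge\lambda$. Then $\lambda_{J+2}<\lambda$, and so
\begin{equation}\label{eq:last}
\lambda_{J+1}\le256K_1d^2\lambda .
\end{equation}

\emph{A product bound.} Call $i$ \emph{tame} if $|x_i|\le K_1$. Condition on the set of tame indices, and on every $x_i$ that is not tame or lies outside $I_1\cup\cdots\cup I_J$. Then $\ip yx$ is a constant plus $Z_1+\cdots+Z_J$, where $Z_j$ is the sum of $y_ix_i$ over the tame $i\in I_j$. The $Z_j$ are conditionally independent. For each $j\le J$,
\[
\sum_{j'>j}|Z_{j'}|\le2K_1\lambda_{j+1}=a_j/8\qquad\text{and}\qquad\lambda\le a_j/8 .
\]
So if $Z_1+\cdots+Z_J$ is within $\lambda$ of a point $z$, then for every $j$ the partial sum $Z_1+\cdots+Z_j$ is within $a_j/4$ of $z$. Revealing the $Z_j$ in order, the conditional probability of this is at most $\prod_j\Lcal(Z_j,a_j/4)$.

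\emph{A single block.} Let $g_j$ be the number of tame indices in $I_j$. If $g_j\ge1$, then
\begin{equation}\label{eq:oneblock}
\Lcal(Z_j,a_j/4)\le\min\{1-c,\ C/\sqrt{g_j}\}.
\end{equation}
For the first bound, note that $|y_i|>a_j/2$ on $I_j$, and that a variable bounded by $K_1$ with variance at least $1/2$ falls in any given interval of radius $1/2$ with probability at most $1-c$. The second bound is (F4), with $V\ge g_ja_j^2/8$ and $a=2K_1a_j$.

The $g_j$ are independent. Each is positive with probability at least $1/2$. By Chebyshev's inequality, it is at least $|I_j|/4$ except with probability $C/|I_j|$. Hence the expectation of the right side of \eqref{eq:oneblock}, read as $1$ when $g_j=0$, is at most
\[
\min\{1-c/2,\ C2^{-k_j/4}\}\le\Big(\frac{2^{-k_j}}{16K_1}\Big)^{c'}=\Big(\frac{\lambda_{j+1}}{\lambda_j}\Big)^{c'},
\]
for a small constant $c'>0$. The product over $j\le J$ is $(\lambda_{J+1}/\|y\|)^{c'}$, and \eqref{eq:last} finishes the proof. \hfill$\square$

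\section{Proof of Lemma \ref{lem:block}}\label{app:block}

By (F3), $\|A\|\le1/\sigma+C\sqrt n\le R$, except with exponentially small probability.

Fix $t<t'$, put $r=t'-t$, and condition on $\Fcal_t$. Let $A'$ consist of columns $t+1,\ldots,t'$ of $A$. For $I\subset J_t$ with $|I|=r$, the vectors $y_{t,i}$, $i\in I$, are linearly independent, since on the coordinates $I$ they form an identity matrix. Let the columns of $\Pi_I$ be an orthonormal basis of their span. The $r\times r$ matrix $Z_I=\Pi_I^TA'$ has independent columns. Put $\theta=1/(4\sqrt n)$ and $q=\lceil C_2\sqrt{r\ell}\,\rceil$, with $C_2$ a large constant.

We show that with high probability every $Z_I$ has fewer than $q$ singular values in $[0,\theta]$. This is trivial if $q>r$. Otherwise, suppose $\|Z_Iv\|\le\theta\|v\|$ on a subspace of dimension $q$. Take a basis matrix of this subspace, and multiply it by the inverse of a $q\times q$ submatrix whose determinant has largest magnitude. By Cramer's rule, the new basis has all entries bounded by $1$, and it contains a $q\times q$ identity matrix. It follows that there are $q$ columns of $Z_I$, each within $\theta\sqrt r\le1/4$ of the span of the other $r-q$ columns.

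Fix the $q$ column indices and condition on the other columns. Project on a $q$-dimensional subspace orthogonal to their span. By (F2), each of the $q$ projected columns has norm at most $1/4$ with probability at most $2e^{-cq}$, independently. There are at most $n^{2r}$ choices of $I$ and of the column indices. The total probability is thus at most
\[
n^{2r}\,(2e^{-cq})^q\le n^{-\alpha-4}
\]
when $C_2$ is large. This permits a union bound over $t$ and $t'$.

Now take $I=\{p_{t+1},\ldots,p_{t'}\}$. By \eqref{eq:y}, each $i\in J_{t'}$ has $y_{t',i}=y_{t,i}-\Pi_Iv_i$ for some $v_i\in\Rbb^r$. Since $y_{t',i}$ is orthogonal to the columns of $A'$,
\[
\|Z_I^Tv_i\|=\|A'^Ty_{t,i}\|\le Rm_t .
\]
Split $v_i=v_i'+v_i''$, where $v_i'$ is its projection on the left singular vectors of $Z_I$ with singular value above $\theta$. Then $\|v_i'\|\le4\sqrt n\,Rm_t$, and all the $v_i''$ lie in one subspace of dimension less than $q$. Up to a matrix of rank less than $q$, the Schur complement at time $t'$ therefore has entries
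\[
\ip{y_{t,i}-\Pi_Iv_i'}{Ae_j},
\]
which are at most $R(1+4\sqrt n\,R)\,m_t\le R^3m_t$ in magnitude. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{wilkinson} J.~H. Wilkinson, ``Error analysis of direct methods of matrix inversion,'' \emph{J. ACM}, vol.~8, pp.~281--330, 1961.

\bibitem{TS} L.~N. Trefethen and R.~S. Schreiber, ``Average-case stability of Gaussian elimination,'' \emph{SIAM J. Matrix Anal. Appl.}, vol.~11, pp.~335--360, 1990.

\bibitem{TB} L.~N. Trefethen and D.~Bau, \emph{Numerical Linear Algebra}. SIAM, 1997.

\bibitem{HT} H.~Huang and K.~Tikhomirov, ``Average-case analysis of the Gaussian elimination with partial pivoting,'' \emph{Probab. Theory Related Fields}, 2024; arXiv:2206.01726.

\bibitem{urschel} J.~Urschel, ``On the growth factor of random matrices,'' arXiv:2610.06785, 2026.

\bibitem{JB} A.~Joseph and A.~R. Barron, ``Fast sparse superposition codes have exponentially small error probability for $R<\mathcal C$,'' arXiv:1207.2406, 2012.

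\bibitem{tref} L.~N. Trefethen, ``Instability of Gaussian elimination is exponentially rare (proof of partial result),'' arXiv:2610.04761, 2026.

\bibitem{SY} D.~A. Spielman and X.~Yu, ``Large growth happens: Gaussian elimination with partial pivoting on random matrices,'' arXiv:2610.08701, 2026.

\bibitem{SST} A.~Sankar, D.~A. Spielman, and S.-H. Teng, ``Smoothed analysis of the condition numbers and growth factors of matrices,'' \emph{SIAM J. Matrix Anal. Appl.}, vol.~28, pp.~446--476, 2006.

\bibitem{sankar} A.~Sankar, \emph{Smoothed Analysis of Gaussian Elimination}. Ph.D. thesis, MIT, 2004.

\bibitem{TV} T.~Tao and V.~Vu, ``Smooth analysis of the condition number and the least singular value,'' \emph{Math. Comp.}, vol.~79, pp.~2333--2352, 2010.

\bibitem{nguyen} H.~H. Nguyen, ``Random matrices: Overcrowding estimates for the spectrum,'' \emph{J. Funct. Anal.}, vol.~275, pp.~2197--2224, 2018.

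\bibitem{SW} P.~von Soosten and S.~Warzel, ``Random characteristics for Wigner matrices,'' \emph{Electron. Commun. Probab.}, vol.~24, 2019.

\bibitem{RV08} M.~Rudelson and R.~Vershynin, ``The Littlewood--Offord problem and invertibility of random matrices,'' \emph{Adv. Math.}, vol.~218, pp.~600--633, 2008.

\bibitem{RV13} M.~Rudelson and R.~Vershynin, ``Hanson--Wright inequality and sub-gaussian concentration,'' \emph{Electron. Commun. Probab.}, vol.~18, no.~82, 2013.

\bibitem{vershynin} R.~Vershynin, \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{feller} W.~Feller, \emph{An Introduction to Probability Theory and Its Applications}, vol.~II, 2nd ed. Wiley, 1971.

\end{thebibliography}

\end{document}
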